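\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\zero}{\mathbf 0}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\title{An Optimal Deterministic Approximation for Non-monotone
Submodular Maximization under Matroid Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For maximizing a non-negative submodular function under a matroid constraint,
the best known ratios are $0.401$ for deterministic algorithms and
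$2\sqrt3-3-\eps$ for randomized ones, and neither is known to be tight.
We give a deterministic algorithm with the optimal ratio. We define a constant
$\gamma$ by a variational formula and prove that, for every fixed $\eps>0$,
the ratio $\gamma-\eps$ is achieved deterministically in polynomial time,
whereas $\gamma+\eps$ requires exponentially many value queries, even with
randomization and on partition matroids. Known results place $\gamma$ between
$2\sqrt3-3>0.4641$ and $0.47044$. Thus the deterministic guarantee rises from
$0.401$ to more than $0.464$, and no randomized algorithm improves on it in
the limit $\eps\to0$.

The algorithm searches for fractional solutions that a fixed family of
marginal-value tests cannot tell apart from the optimum. If none of them
rounds to a good set, the analysis turns them into an instance that is hard
for every algorithm.
\end{abstract}

\section{Introduction}

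Cuts, coverage and entropy all have diminishing returns, and maximizing such a
submodular function over the independent sets of a matroid is a basic problem
in approximation algorithms. The monotone case is settled. Continuous greedy
achieves $1-1/e$~\cite{CCPV}, polynomially many queries cannot do
better~\cite{NW}, and the same ratio is achieved deterministically up to an
arbitrarily small loss~\cite{BFdet}.

For non-monotone functions, randomized algorithms progressed from
$1/e$~\cite{FNS} through $0.372$~\cite{EN} and $0.385$~\cite{BF19} to
$0.401$~\cite{BF24}. Aggarwal and Lu~\cite{AL} recently reached $4/9-\eps$,
and Aggarwal and Du~\cite{AD} reached $2\sqrt3-3-\eps$. Both run an online
linear learner on an explicit vector field, in the framework of Pedramfar and
Aggarwal~\cite{PA}. On the negative side, the symmetry-gap method of
Vondr\'ak~\cite{Von} gave the bound $0.478$~\cite{OGV}. This was lowered to
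$8/17$ by Feldman and Kuhnle~\cite{FK} and to $\beta_*<0.47044$ in~\cite{AL}.

Deterministic algorithms have followed at a distance
(Table~\ref{tab:results}). Buchbinder and Feldman~\cite{BF25} obtained
$1/e-\eps$ by means of the extended multilinear extension. Chen et
al.~\cite{CGLSZ} raised this to $0.385-\eps$, and Chen, Lin, Sun and
Zhang~\cite{CLSZ} to $0.401$. Each of these results derandomizes one particular
algorithm.

\begin{table}[t]
\centering\small
\caption{Guarantees for non-negative submodular maximization under a matroid
constraint.}
\label{tab:results}
\begin{tabular}{lcl}
\hline
Reference & Approximation & Type\\
\hline
Lee et al.~\cite{LMNS} & $1/4-\eps$ & deterministic\\
Buchbinder and Feldman~\cite{BF25} & $1/e-\eps$ & deterministic\\
Chen et al.~\cite{CGLSZ} & $0.385-\eps$ & deterministic\\
Chen et al.~\cite{CLSZ} & $0.401$ & deterministic\\
Aggarwal and Lu~\cite{AL} & $4/9-\eps$ & randomized\\
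Aggarwal and Du~\cite{AD} & $2\sqrt3-3-\eps$ & randomized\\
This work (Theorem~\ref{thm:main}) & $\gamma-\eps$, where $\gamma\ge2\sqrt3-3$
 & deterministic, optimal\\
\hline
\end{tabular}
\end{table}

Let $f:2^{\N}\to\R_{\ge0}$ be submodular and let $\M$ be a matroid on $\N$,
where $|\N|=n$. They are given by a value oracle and an independence oracle,
and the goal is to maximize $f$ over the independent sets. The results above
leave the following question.

\medskip
\textit{Is there an efficient algorithm with the optimal approximation ratio,
and can it be deterministic?}

\paragraph{Our contribution.}
The answer to both parts is yes. Call a $C^2$ function on a box \emph{DR} if
all its second partial derivatives, including the unmixed ones, are
non-positive. Let $p\in(0,1)^k$ be rational, and let $\Phi(u,v)$ be a
non-negative DR function on $[0,1]^k\times[0,1]^k$ with $\Phi(\one,\zero)>0$.
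Put
\[
 T_c=(1-p_c)\,\partial_{u_c}-p_c\,\partial_{v_c}\qquad(c=1,\dots,k).
\]
We call $(\Phi,p)$ \emph{balanced} if $T_c\Phi(y,y)=0$ for all $c$ and all
$y\in[0,1]^k$. Define
\begin{equation}\label{eq:gamma}
 \gamma=\inf_{k\ge1}\ \inf_{(\Phi,p)\text{ balanced}}\
 \frac{\max_{\zero\le y\le p}\Phi(y,y)}{\Phi(\one,\zero)} .
\end{equation}
One should think of $k$ large classes of elements, with a hidden optimum
occupying a $p_c$ fraction of class $c$. A set takes a $u_c$ fraction of the
hidden elements of the class and a $v_c$ fraction of the others. Balance says
that the two kinds have equal marginal values whenever $u=v$. This is a
consequence of the group symmetry in~\cite{Von}, and we keep only this
consequence.

\begin{theorem}\label{thm:main}
Fix $\eps>0$.
\begin{enumerate}
\item[(i)] There is a deterministic polynomial-time
$(\gamma-\eps)$-approximation algorithm for maximizing a non-negative
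submodular function under a matroid constraint.
\item[(ii)] There is $c>0$ such that, for infinitely many $n$, no randomized
algorithm making at most $e^{cn}$ value queries achieves an expected ratio of
$\gamma+\eps$ on all $n$-element instances with a partition matroid.
\end{enumerate}
\end{theorem}

The optimal ratio is therefore unchanged if we allow randomness, unbounded
computation or subexponentially many queries, or if we restrict to partition
matroids. Part~(ii), applied to the polynomial-query algorithm of~\cite{AD},
gives $\gamma\ge2\sqrt3-3$. Part~(i), combined with the query lower bound
of~\cite[Section~8]{AL}, gives $\gamma\le\beta_*$. These two results are not
used in the proof of the theorem.

\begin{corollary}
We have $2\sqrt3-3\le\gamma<0.47044$. In particular, there is a deterministic
polynomial-time $0.464$-approximation algorithm.
\end{corollary}

We do not determine the numerical value of $\gamma$, and the algorithm does not
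need it. As in Raghavendra's theorem on constraint
satisfaction~\cite{Rag}, optimality follows by converting any failure of the
algorithm into a hard instance. The algorithm uses online learning as
in~\cite{PA,AL,AD}, but it tries all combinations of a family of tests rather
than one designed field. This resembles the regularity lemma of Trevisan,
Tulsiani and Vadhan~\cite{TTV}.

The main difficulty comes from elements with tiny fractional values. Elements
with values bounded away from zero can be sampled deterministically by the
Gaussian construction of Adamczyk, Ueltzen and Vondr\'ak~\cite{AUV}, which we
extend from the uniform distribution to other constant probabilities. For the
tiny values we use instead a non-oblivious local search in the style
of~\cite{FW,BFdet,CLSZ}. It certifies only an inequality, whereas balance is an
equation. Lemma~\ref{lem:convert} shows that the inequality suffices.

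\paragraph{Organization.}
Section~\ref{sec:prelim} collects tools and parameters, and
Section~\ref{sec:alg} describes the algorithm and its subroutines.
Section~\ref{sec:analysis} proves both parts of Theorem~\ref{thm:main}, and
Section~\ref{sec:conclusion} states what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and submodular functions}

We write $[k]=\{1,\dots,k\}$ and $f(A\mid X)=f(X\cup A)-f(X)$, and we identify
an element with its singleton. The \emph{multilinear extension} of a set
function at $x\in[0,1]^{\N}$ is its expectation on a set that contains each $i$
independently with probability $x_i$. For a submodular function it is DR. A DR
function has a non-increasing gradient and is concave along non-negative
directions.

\begin{lemma}\label{lem:dr}
Let $\Phi$ be a non-negative DR function on a unit cube, let $y,\xi$ lie in the
cube, and let $\sigma\in[0,1]$.
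\begin{enumerate}
\item[(a)] $\Phi((1-\sigma)y+\sigma\xi)\ge(1-\sigma)^2\Phi(y)$. If $\xi\le y$,
the factor improves to $1-\sigma$.
\item[(b)] If the coordinates of $y$ are multiples of $1/L$, and $y'$ agrees
with $y$ wherever $y$ is $0$ or $1$, then
$|\Phi(y')-\Phi(y)|\le2L\|y'-y\|_\infty\max\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), move from $y$ by $-\sigma(y-\xi)^+$ and then by $\sigma(\xi-y)^+$.
Each move covers a $\sigma$ fraction of a segment in the cube on which $\Phi$
is concave and non-negative. For (b), we may assume
$\sigma=L\|y'-y\|_\infty\le1$. Each of $y,y'$ is then $1-\sigma$ times the
other plus $\sigma$ times a point of the cube, so (a) applies in both
directions.
\end{proof}

The \emph{Lov\'asz extension} of a submodular $h$ is
$\widehat h(x)=\int_0^1h(\{i:x_i>t\})\,dt$. We use three standard facts about
it; see~\cite{Bach}.
\begin{itemize}
\item A random set $R$ with marginals $x$ has $\E h(R)\ge\widehat h(x)$, with
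equality if its possible values form a chain.
\item Hence, if $h\ge0$ and all marginals are at most $\sigma$, then
$\E h(X\cup R)\ge(1-\sigma)h(X)$.
\item If $0\le h\le B$, then $\widehat h$ is $3B$-Lipschitz in the maximum
norm. Indeed, the positive entries of a greedy vector sum to at most $B$, and
all its entries sum to at least $-B$.
\end{itemize}

\subsection{Matroids}

We delete all loops and write $P(\M)$ for the independence polytope. It is
down-closed, and membership and Euclidean projection are computable in
polynomial time~\cite{GLS,Sch}. We use two further facts from~\cite{Sch}.
First, for bases $A,A'$ there is a bijection $\pi:A\to A'$ fixing $A\cap A'$
such that every $A'-\pi(i)+i$ is a base. Second, if $S$ is a positive integer,
$x\in P(\M)$ and $Sx$ is integral, then
\begin{equation}\label{eq:residual}
 \{z\in[0,1]^{\N}:x+z/S\in P(\M)\}
\end{equation}
is the independence polytope of a matroid, since it is a contraction of an
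integral polymatroid intersected with the unit cube.

\subsection{Rounding and Gaussian comparison}

The first theorem is the rounding theorem for the extended multilinear
extension.

\begin{theorem}[{\cite[Theorem~1.2]{BF25}}]\label{thm:eme}
Let $R$ be the union of a constant number of given sets, each activated
independently with a given probability. If the marginal vector of $R$ lies in
$P(\M)$, then an independent set of value at least $\E f(R)$ can be found
deterministically in polynomial time.
\end{theorem}

\begin{theorem}[{\cite[Theorem~2.3]{AUV}}]\label{thm:slepian}
Let $V,V'\in\R^{\N}$ be centered Gaussian vectors with unit variances such that
$\E V_iV_j\le\E V'_iV'_j$ for all $i\ne j$. For every non-negative submodular
$h$ and all thresholds $b_i\in[-\infty,\infty]$,
\[
 \E h(\{i:V_i\le b_i\})\ge\E h(\{i:V'_i\le b_i\}).
\]
\end{theorem}

\subsection{Parameters}

Fix a rational $\eps\in(0,1/10)$. We achieve the ratio $\gamma-O(\eps)$ with an
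absolute implied constant. Put $W=2\lceil\eps^{-2}\rceil$,
$m=\lceil W/\eps\rceil$ and $\theta_1=\eps$. For each \emph{scale}
$s=1,\dots,m$ in turn, put $K_s=\lceil1/(\eps\theta_s)\rceil$. Let $S_s$ be a
multiple of $K_s$, and let $\eta_s>0$ be rational, such that
Lemma~\ref{lem:convert} holds for $(K_s,S_s,\eta_s)$. Then put
\[
 B_s=1+(S_s+1)W,\qquad \theta_{s+1}=\frac{\eps}{2B_s}.
\]
The numbers $\theta_s$ decrease, and $K_s,S_s,B_s$ increase. Finally, set
\begin{equation}\label{eq:params}
 \eta=\min\{\eps,\eta_1,\dots,\eta_m\},\qquad
 L=\Bigl\lceil\frac{8K_m^2B_m}{\eps\eta}\Bigr\rceil,\qquad
 \delta=\frac{\eta}{10L}.
\end{equation}
All of these are constants depending only on $\eps$. We omit the index $s$ when
the scale is fixed.

\section{Algorithm}\label{sec:alg}

\subsection{Overview}

Suppose we knew a point $x\in P(\M)$ that predicts the optimum $O$ in the
following sense. When elements are grouped by their value in $x$, the elements
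of $O$ receive exactly their predicted share of the marginal value of each
group, at every point that is constant on groups. The instance would then be
balanced, and by~\eqref{eq:gamma} some such point below $x$ would have value at
least $\gamma f(O)$.

Each of these requirements is a linear test in $\one_O$. Online gradient ascent
can satisfy any single weighted combination of tests without knowing $O$. We
run it for all combinations in a net. By the minimax theorem, some distribution
over the visited points then passes all tests at once. This distribution is
needed only in the analysis.

\subsection{Main procedure}

The algorithm first applies Lemma~\ref{lem:weights} below, which replaces $f$
by a function with bounded marginals. Outside that lemma, $f$ denotes the new
function and $O$ an optimal independent set for it. We normalize $f(O)=1$, the
case $f(O)=0$ being trivial. The weights $w_i=\max\{f(i\mid\varnothing),0\}$
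then satisfy
\begin{equation}\label{eq:weights}
 \ip wx\le W\qquad\text{for all }x\in P(\M).
\end{equation}
All values of $f$ are at most $n+1$. The largest value of a set of size at most
one lies in $[1/(n+1),1]$, so the algorithm can choose inverse-polynomial
tolerances without knowing the normalization.

\paragraph{States.}
Fix $x\in P(\M)$ and a scale $s$. An element $i$ is \emph{big} if
$x_i>\theta_s$, \emph{small} if $x_i\le\theta_{s+1}$, and \emph{medium}
otherwise. With $k=K-1$ and $p_c=c/K$, the big elements fall into the classes
\[
 C_c=\{i\text{ big}:c<Kx_i\le c+1\}\qquad(c\in[k]),
\]
and $(1-\eps)x_i\le p_c<x_i$ for $i\in C_c$. A set $G$ of small elements is
\emph{admissible} if
\[
 \sum_cp_c\one_{C_c}+\one_G/S\in P(\M).
\]
A \emph{state} consists of $x$ and, for every scale, an admissible set $G$
partitioned into $L$ possibly empty \emph{blocks} $D_1,\dots,D_L$. We write
\[
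 C=G\cup\bigcup_cC_c,\qquad Z=\{\text{small elements}\}\setminus G,\qquad
 Y=\{\text{medium elements}\}\cup G .
\]
Since $\one_C/S\in P(\M)$, we have $w(C)\le SW$. Hence $f\le B$ on all subsets
of $C\cup O$.

For $y\in[0,1]^k$ and $t\in[0,1]$, let $\val(y,t)$ be the expected value of a
set that contains each element of $C_c$ with probability $y_c$ and each block
with probability $t$, all independently. Call $(y,t)$ \emph{feasible} if
$y\le p$ and $t\le1/S$. The marginal vector of this random set then lies in
$P(\M)$.

\paragraph{The algorithm.}
\begin{enumerate}
\item Replace the objective using Lemma~\ref{lem:weights}.
\item Compute the list of states given by Lemma~\ref{lem:learn}.
\item For every listed state, every scale and every feasible $(y,t)$ whose
coordinates are multiples of $1/L$, compute an independent set using
Lemma~\ref{lem:round}.
\item Take the best of these sets and convert it back using
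Lemma~\ref{lem:weights}(c).
\end{enumerate}

\subsection{Bounding the marginals}

We place a greedily chosen block behind every query, as in the splitting step
of~\cite{BF25}. In this subsection $f$ is the input function.

\begin{lemma}\label{lem:weights}
In polynomial time one can construct a value oracle for a non-negative
submodular $f'$ with the following properties, where $\OPT$ and $\OPT'$ are the
optimal values for $f$ and $f'$.
\begin{enumerate}
\item[(a)] $\OPT'\ge(1-\eps)\OPT$.
\item[(b)] The weights $w_i=\max\{f'(i\mid\varnothing),0\}$ satisfy
$w(I)\le W\OPT'$ for every independent $I$.
\item[(c)] From an independent set $X$ one can compute in polynomial time an
independent set of $f$-value at least $(1-3\eps)f'(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell=W/2$, and start with empty sets $P_1,\dots,P_\ell$. Repeatedly add an
unused element $i$ to a set $P_j$, keeping $\bigcup_jP_j$ independent and
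maximizing the gain $f(i\mid P_j)$, as long as a positive gain is available.
Put $f'(X)=\ell^{-1}\sum_jf(X\cup P_j)$. The $P_j$ are disjoint, so
$f'(X)\ge(1-1/\ell)f(X)$, which gives (a).

The successive gains are non-increasing. For $\tau>0$, the elements chosen with
gain at least $\tau$ span every $i$ with $w_i\ge\tau$, since otherwise $i$
would offer a gain of at least $\tau$ at the next step. Thus $I$ contains at
most that many such elements. Integrating over $\tau$ gives
$w(I)\le\sum_j(f(P_j)-f(\varnothing))\le\ell\OPT\le W\OPT'$.

For (c), activate $X$ with probability $1-\eps$ and each $P_j$ with probability
$\eps$. The marginal vector lies in $P(\M)$. Condition on $X$ and exactly
$a\ge1$ of the $P_j$ being active, and single out one active $P_j$ at random.
Each other one is active with probability $(a-1)/(\ell-1)\le a/\ell$, so the
expected value is at least $(1-a/\ell)f'(X)$. The overall expectation is
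therefore at least
$(1-\eps)\bigl(1-(1-\eps)^\ell-\eps\bigr)f'(X)\ge(1-3\eps)f'(X)$. Now apply
Theorem~\ref{thm:eme}.
\end{proof}

\subsection{Deterministic sampling and rounding}

The next lemma is proved for the uniform distribution in~\cite{AUV}. The
construction and the lower bound follow that paper, and we include a proof for
general thresholds.

\begin{lemma}\label{lem:sampler}
For fixed $L\in\mathbb N$ and $\zeta>0$, one can compute in polynomial time a
distribution of $U\in[L]^{\N}$, with polynomial support, such that the
following holds. For every submodular $h:2^{\N}\to[0,B]$ with multilinear
extension $H$, and every $a\in\{0,\dots,L\}^{\N}$,
\[
 \bigl|\E h(\{i:U_i\le a_i\})-H(a/L)\bigr|\le\zeta B .
\]
\end{lemma}

\begin{proof}
Let $\beta>0$ be a small constant. Greedily construct $n$ words of length
$O_\beta(\log n)$ over an alphabet of constant size, any two of which agree in
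at most a $\beta^2$ fraction of positions. Their normalized indicator vectors
are non-negative unit vectors $v_i\in\R^d$, with $d=O_\beta(\log n)$ and
$\ip{v_i}{v_j}\le\beta^2$ for $i\ne j$.

Let $g\in\R^d$ and $g_0\in\R$ be independent standard Gaussians. Obtain
$\tilde g$ by rounding each coordinate of $g$, independently and without bias,
to a neighboring multiple of $\beta^2$. With $\mathsf N$ the standard normal
distribution function, put
\[
 U_i=\Bigl\lceil L\,\mathsf N\Bigl(
 \frac{\ip{v_i}{\tilde g}+\beta g_0}{\sqrt{1+\beta^2}}\Bigr)\Bigr\rceil,
 \qquad R=\{i:U_i\le a_i\}.
\]
Define $R^0$ in the same way with $g$ in place of $\tilde g$. Its marginals are
exactly $a/L$. Given $g$, the error $\ip{v_i}{\tilde g-g}$ has mean absolute
value at most $\beta^2$, and $\beta g_0$ has density at most $1/\beta$. So the
conditional marginals of $R$ and $R^0$ given $g$ differ by $O(\beta)$. They
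coincide when $a_i\in\{0,L\}$.

\emph{Upper bound.}
The indicator of $i\in R$ is a non-increasing function of the independent
variables $\tilde g_1,\dots,\tilde g_d,g_0$, and $h(i\mid R-i)$ is a
non-decreasing function of them. By Harris's inequality~\cite{Har}, replacing
the indicator by an independent copy does not decrease $\E h(R)$. Doing this
for all $i$ in turn bounds $\E h(R)$ by the value of $H$ at the marginals of
$R$. By Lemma~\ref{lem:dr}(b), this is at most $H(a/L)+O(L\beta B)$.

\emph{Lower bound.}
Given $g$, the possible values of $R^0$ form a chain. The facts about the
Lov\'asz extension give $\E h(R)\ge\E h(R^0)-O(\beta B)$. The Gaussians defining
$R^0$ have covariances at most $2\beta^2$. By Theorem~\ref{thm:slepian},
$\E h(R^0)$ does not increase if we replace them by
$\sqrt{1-2\beta^2}\,g'_i+\sqrt2\beta g'_0$, where the $g'_i$ are independent
standard Gaussians. Given $g_0'$, the resulting set has independent elements,
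with probabilities within $O(\beta(1+|g'_0|))$ of $a/L$ and exact when
$a_i\in\{0,L\}$. Lemma~\ref{lem:dr}(b) yields
$\E h(R)\ge H(a/L)-O(L\beta B)$.

\emph{Support.}
By Markov's inequality, $\|\tilde g\|^2\le2d/\beta$ with probability at least
$1-\beta$. This ball contains $2^{O_\beta(d)}=n^{O_\beta(1)}$ grid points, and
each gives at most $nL+1$ values of $U$ as $g_0$ varies. Keeping only these
outcomes and approximating the one-dimensional Gaussian integrals gives a
rational distribution within total variation $O(\beta)$. Take $\beta$ to be a
small multiple of $\zeta/L$.
\end{proof}

To round, we use this sampler to split each class into a constant number of
parts, and then activate whole parts.

\begin{lemma}\label{lem:round}
Given a state, a scale and a feasible $(y,t)$ whose coordinates are multiples
of $1/L$, one can find in polynomial time an independent set of value at least
$\val(y,t)-\eps$.
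\end{lemma}

\begin{proof}
Let $\ell$ be a constant with $2LBk/\sqrt\ell\le\eps/2$. For $c\in[k]$ and
$j\in[\ell]$, draw independent sets $X_{c,j}$ from Lemma~\ref{lem:sampler},
with $\ell!$ levels, accuracy $\eps/(2k\ell B)$ and common probability
$1/(\ell-j+1)$. Partition $C_c$ into $\ell$ parts by assigning each element to
the first $j$ for which $X_{c,j}$ contains it. Activate each part of $C_c$ with
probability $y_c$ and each block with probability $t$. For every outcome of the
$X_{c,j}$, the marginal vector of the union lies in $P(\M)$.

Fix the activation pattern and all samples except one, say $X$. The union then
has the form $A\cup(A'\cap X)$ or $A\cup(A'\setminus X)$, for fixed disjoint
$A,A'\subseteq C$. In both cases its value is a submodular function of $X$ with
range in $[0,B]$. We may thus replace the samples one at a time by sets with
independent elements, changing the expected value by at most $\eps/2$ in total.

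After this replacement the partitions are uniformly random. The expected value
is $\E\val(y',t)$, where $y'_c$ is the fraction of active parts of $C_c$. Since
$\E\|y'-y\|_\infty\le k/\sqrt\ell$, Lemma~\ref{lem:dr}(b) bounds it below by
$\val(y,t)-\eps/2$. Hence some outcome of the original samples has expected
value at least $\val(y,t)-\eps$. Enumerate the polynomially many outcomes and
apply Theorem~\ref{thm:eme} to each.
\end{proof}

\subsection{Tests}

Let $U$ be the sampler of Lemma~\ref{lem:sampler} with $L$ levels and accuracy
$\delta/B_m$. Fix a state and a scale. For $a\in\{0,\dots,L\}^k$ and
$0\le j\le L$, let $J$ be a uniformly random $j$-subset of $[L]$, independent
of $U$, and put
\[
 X_{a,j}=\bigcup_c\{i\in C_c:U_i\le a_c\}\cup\bigcup_{b\in J}D_b,
 \qquad \Pi_{a,j}=\E f(X_{a,j}).
\]
Fix an order of $\N$ and write $o=\one_O$. Each \emph{test} consists of a
vector $g$, which the algorithm can compute, and a value
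\[
 \tau=\ip g{o-x}+\text{offset}.
\]
Unspecified coordinates of $g$ and unspecified offsets are zero. Every scale
has the following tests.

\begin{description}
\item[Balance tests.] For $c\in[k]$, $a\in\{0,\dots,L-1\}^k$ and
$0\le j\le L$, let $H=\{i\in C_c:U_i=a_c+1\}$. For $i\in C_c$, put
\[
 b_i=L\,\E\bigl[\one[i\in H]\,f(i\mid X_{a,j}\cup\{i'\in H:i'<i\})\bigr],
 \qquad g_i=\frac{p_c}{x_i}\,b_i .
\]
\item[Slope tests.] For $a\in\{0,\dots,L\}^k$ and $j\in[L]$, put
$g_i=g^{a,j}_i=\E f(i\mid X_{a,j})$ for $i\in Z$. The offset is
$\ip{g^{a,j}}x-\frac LS(\Pi_{a,j}-\Pi_{a,j-1})$.
\item[Top test.] Order $Z$ by non-increasing $x_i$. For $i\in Z$, let $d_i$ be
the marginal of $i$ with respect to $C$ and the earlier elements of $Z$. Put
$g_i=-d_i$. (A greedy vector of this kind is also used in~\cite{AD}.)
\item[Loss test.] Put $g_i=w_i$ for $i\in Y$.
\end{description}
The number of tests is constant, and their index set does not depend on the
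state.

\subsection{Local search and gradient ascent}

Gradient ascent controls the linear part of the tests. The blocks are chosen to
control the offsets.

\begin{lemma}\label{lem:local}
Given $x\in P(\M)$, a scale and multipliers $\lambda_{a,j}\in[0,1]$, one can
find in polynomial time an admissible $G$ and blocks such that
\[
 \sum_{a,j}\lambda_{a,j}\Bigl(\ip{g^{a,j}}x-\frac LS(\Pi_{a,j}-\Pi_{a,j-1})\Bigr)
 \le\frac\delta{3m}.
\]
\end{lemma}

\begin{proof}
Since $K$ divides $S$, the admissible sets form a matroid
by~\eqref{eq:residual}. Starting from $G=\varnothing$, run a local search on
the bounded potential
\[
 \Omega=\sum_{a,j}\lambda_{a,j}\frac Lj\,\Pi_{a,j}.
\]
A move deletes an element of $G$, inserts an element of $Z$ into a block, or
does both, and it must keep $G$ admissible. Accept a move if it gains more than
an inverse-polynomial tolerance $\rho\le\delta/(6mn)$. The search stops after
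polynomially many moves.

Each block belongs to $J$ with probability $j/L$. So the gain from inserting
$i\in Z$, averaged over the $L$ blocks, is
$\bar g_i=\sum_{a,j}\lambda_{a,j}g_i^{a,j}$. Let $l_i$ be the loss from
deleting $i\in G$. For $b\in J$, submodularity gives
$\sum_{i\in D_b}f(i\mid X_{a,j}-i)\le f(X_{a,j})-f(X_{a,j}\setminus D_b)$.
Summing over $b\in J$ and taking expectations, we get
\begin{equation}\label{eq:losses}
 \sum_{i\in G}l_i\le L\sum_{a,j}\lambda_{a,j}(\Pi_{a,j}-\Pi_{a,j-1}).
\end{equation}
A deletion can only increase the gain of a subsequent insertion. At
termination we therefore have $l_{i'}\ge-\rho$ for $i'\in G$. We also have
$\bar g_i\le\rho$ if $G+i$ is admissible, and $\bar g_i\le l_{i'}+\rho$ if
$G-i'+i$ is admissible.

Let $I\subseteq Z$ be admissible. Extend $I$ and $G$ to maximal admissible
subsets of $I\cup G$ and apply the exchange bijection. Every $i\in I$ can then
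either be added to $G$ or be exchanged with its own element of $G$. Hence
$\bar g(I)\le\sum_{i\in G}l_i+2n\rho$. The restriction of $Sx$ to $Z$ has
entries at most $S\theta_{s+1}\le1$ and lies in the polytope of the admissible
sets. It is thus a convex combination of such sets $I$, and
$S\ip{\bar g}x\le\sum_{i\in G}l_i+2n\rho$. Combine this
with~\eqref{eq:losses}.
\end{proof}

\begin{lemma}\label{lem:learn}
One can compute in polynomial time a list of states that supports a
distribution $\mu$ with $|\E_\mu\tau|\le\delta$ for every balance test and
$\E_\mu\tau\le\delta$ for every other test.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the box of multiplier vectors with an entry in $[-1,1]$ for
each balance test and an entry in $[0,1]$ for each other test. Write
$\boldsymbol\tau$ for the vector of all test values of a state. Its entries are
$O_\eps(n^2)$ and $\Lambda$ has constant dimension. So $\Lambda$ has a net of
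polynomial size such that moving to the nearest net point changes
$\ip\lambda{\boldsymbol\tau}$ by at most $\delta/3$.

For each $\lambda$ in the net, run projected gradient ascent over $P(\M)$ from
$x^1=\zero$. In round $r$, complete $x^r$ to a state by applying
Lemma~\ref{lem:local} at every scale, and add this state to the list. Let $g^r$
be the $\lambda$-weighted sum of its test vectors, and let $x^{r+1}$ be the
projection of $x^r+\xi g^r$ onto $P(\M)$. Projection does not increase the
distance to $o$, which gives the usual bound~\cite{Zin}
\[
 \frac1T\sum_{r=1}^T\ip{g^r}{o-x^r}\le\frac n{2\xi T}+\frac\xi2\max_r\|g^r\|^2 .
\]
Since $\|g^r\|=O_\eps(n^{3/2})$, polynomial values of $1/\xi$ and $T$ make this
at most $\delta/3$. The weighted offsets contribute at most $\delta/3$ by
Lemma~\ref{lem:local}.

Thus, for every $\lambda\in\Lambda$, some listed state has
$\ip\lambda{\boldsymbol\tau}\le\delta$. By the minimax theorem, a single
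distribution $\mu$ has $\ip\lambda{\E_\mu\boldsymbol\tau}\le\delta$ for all
$\lambda\in\Lambda$. Take $\lambda$ to be a signed unit vector.
\end{proof}

\section{Analysis and implementation}\label{sec:analysis}

The distribution $\mu$ yields an approximately balanced object, which we call a
model. Let $K\ge2$, $k=K-1$, $p_c=c/K$, $\sigma=\eps/K$ and
$Q=[\sigma,1-\sigma]^k\times[0,1]$. A \emph{$(K,S,\eta)$-model} is a pair of
non-negative DR polynomials $\Phi_0,\Phi_1$ in $(u,v,t)\in[0,1]^{2k+1}$ with
the following properties.
\begin{enumerate}
\item[(M1)] $\Phi_1(\one,\zero,0)\le1$, and $\Delta=\Phi_1-\Phi_0$ is
non-increasing in every variable, with values in $[-\eps,1]$.
\item[(M2)] $\int_Q|T_c\Phi_0(y,y,t)|\,dy\,dt\le\eta$ for every $c$.
\item[(M3)] $\int_Q\bigl(\Delta(y,y,t)-\frac1S\partial_t\Phi_0(y,y,t)\bigr)^+
\,dy\,dt\le\eta$.
\end{enumerate}
Its \emph{value} is $\nu=\max\{\Phi_0(y,y,t):y\le p,\ t\le1/S\}$.

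\subsection{From states to a model}

We choose a scale at which the medium elements hardly matter. The variable $t$
then controls the blocks, and $\Delta$ is the contribution of the small
elements of $O$.

\begin{lemma}\label{lem:model}
Let $\mathrm{ALG}$ be the value of the best set found in Step~3. For some scale
there is a $(K,S,\eta)$-model with $\Phi_1(\one,\zero,0)\ge1-4\eps$ and
$\nu\le\mathrm{ALG}+2\eps$.
\end{lemma}

\begin{proof}
In each state, an element is medium at no more than one scale.
By~\eqref{eq:weights}, some scale therefore has
$\E_\mu\sum_{i\text{ medium}}w_ix_i\le W/m\le\eps$. Fix this scale. We also
have $\sum_{i\in G}w_ix_i\le\theta_{s+1}SW\le\eps$, so the loss test gives
\begin{equation}\label{eq:dropped}
 \E_\mu w(O\cap Y)\le3\eps .
\end{equation}

Draw a state from $\mu$. Form $O'$ by keeping each $i\in O\cap C_c$
independently with probability $p_c/x_i\ge1-\eps$. Then draw a set $R$ that
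contains each element of $C_c\cap O'$ with probability $u_c$, each element of
$C_c\setminus O'$ with probability $v_c$, and each block with probability $t$,
all independently. Define
\[
 \Phi_0(u,v,t)=\E f(R),\qquad \Phi_1(u,v,t)=\E f(R\cup(O\cap Z)).
\]
Both are DR polynomials with values in $[0,B]$.

\emph{Values.}
By Lemma~\ref{lem:dr}(a), \eqref{eq:dropped} and
$f(O\setminus Y)\ge1-w(O\cap Y)$, we have
$1\ge\Phi_1(\one,\zero,0)\ge(1-\eps)(1-3\eps)$. Moreover
$\Phi_0(y,y,t)=\E_\mu\val(y,t)$. Rounding a feasible $(y,t)$ down to multiples
of $1/L$ decreases $\val$ by at most $w(C)/L\le\eps$. Lemma~\ref{lem:round} now
gives $\nu\le\mathrm{ALG}+2\eps$.

\emph{Property (M1).}
Since $Z$ is disjoint from $C$, the function $\Delta$ is non-increasing and is
at most $\E f(O\cap Z)\le1$. Its minimum is $\E f(O\cap Z\mid C)$. For the
vector $d$ of the top test, submodularity gives
$f(O\cap Z\mid C)\ge\ip do$, while
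\[
 \ip dx=\int_0^{\theta_{s+1}}f(\{i\in Z:x_i>r\}\mid C)\,dr\ge-\theta_{s+1}B
 =-\eps/2 .
\]
The top test yields $\Delta\ge-\eps/2-\delta\ge-\eps$.

\emph{Property (M2).}
Define $\Phi_{0,j}(u,v)$ and $\Phi_{1,j}(u,v)$ as above, but with exactly $j$
uniformly random blocks. Put $A_j(y)=\Phi_{0,j}(y,y)$. Consider the balance
test $(c,a,j)$, and let $y^-=a/L$ and $y^+=(a+\one)/L$ be the extreme corners
of its grid cell. Its value is
\[
 \tau=\E_{O'}\Bigl[(1-p_c)\sum_{i\in C_c\cap O'}b_i
 -p_c\sum_{i\in C_c\setminus O'}b_i\Bigr].
\]
For a fixed state and a fixed $O'$, write $X=X_{a,j}$. Submodularity gives
\[
 L\,\E f\bigl(H\cap O'\mid X\cup(H\setminus O')\bigr)
 \le\sum_{i\in C_c\cap O'}b_i\le L\,\E f(H\cap O'\mid X).
\]
Given the chosen blocks, every set here is a threshold set of $U$, so
Lemma~\ref{lem:sampler} applies to it with error $\delta$. After averaging over
the state and $O'$, each bound is within $2L\delta$ of a difference quotient of
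$\Phi_{0,j}$ in $u_c$, taken between $(y^-,y^-)$ and $(y^+,y^+)$. Up to this
error, the expected sum therefore lies in the interval
\[
 \bigl[\partial_{u_c}\Phi_{0,j}(y^+,y^+),\
 \partial_{u_c}\Phi_{0,j}(y^-,y^-)\bigr].
\]
This interval also contains $\partial_{u_c}\Phi_{0,j}(y,y)$ for every $y$ in
the cell. The same holds for $C_c\setminus O'$ and $v_c$. Since
$|\E_\mu\tau|\le\delta$, throughout the cell we have
\[
 |T_c\Phi_{0,j}(y,y)|\le\partial_cA_j(y^-)-\partial_cA_j(y^+)+3L\delta .
\]
The cells meeting $[\sigma,1-\sigma]^k$ lie in $[\sigma/2,1-\sigma/2]^k$, where
concavity gives $|\partial_cA_j|\le2B/\sigma$. They lie on at most $kL^{k-1}$
lines of direction $\one$, and the differences telescope along each line. So
the integral of $|T_c\Phi_{0,j}(y,y)|$ over $[\sigma,1-\sigma]^k$ is at most
$4kB/(\sigma L)+3L\delta\le\eta$. For each $t$, the function $\Phi_0$ is an
average of the $\Phi_{0,j}$, and (M2) follows.

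\emph{Property (M3).}
Put $\Delta_j(y)=\Phi_{1,j}(y,y)-\Phi_{0,j}(y,y)$. It is non-increasing in $y$
and $j$, with values in $[-1,1]$. Use the slope test $(a+\one,j)$, the bound
$f(O\cap Z\mid X)\le\sum_{i\in O\cap Z}f(i\mid X)$ and
Lemma~\ref{lem:sampler}. For $y$ in the cell, they give
\[
 \Delta_j(y^+)-5L\delta\le\tfrac LS(A_j-A_{j-1})(y^+)
 \le\tfrac LS(A_j-A_{j-1})(y),
\]
where the last step is submodularity. Let
$\pi_j(t)=\Pr[\operatorname{Bin}(L-1,t)=j-1]$, so that $\int_0^1\pi_j=1/L$.
Then
\[
 \partial_t\Phi_0(y,y,t)=L\sum_{j=1}^L\pi_j(t)(A_j-A_{j-1})(y),\qquad
 \Delta(y,y,t)\le\sum_{j=1}^L\pi_j(t)\Delta_{j-1}(y^-).
\]
The integral in (M3) is therefore at most
$L^{-k-1}\sum_{a,j}(\Delta_{j-1}(y^-)-\Delta_j(y^+))+5L\delta$. Telescoping
along the diagonals of the $(a,j)$ grid bounds this by
$2(k+1)/L+5L\delta\le\eta$.
\end{proof}

\subsection{From a model to a balanced function}

For $p\in(0,1)^k$, write $\bar y_c=p_cu_c+(1-p_c)v_c$. Every function of
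$\bar y$ is annihilated by the operators $T_c$. The symbols
$\partial,\partial'$ denote derivatives in arbitrary coordinates of $(u,v)$. To
absorb small errors we use
\[
 \psi=2-\frac14\Bigl(1+\frac1k\sum_c\bar y_c\Bigr)^2 .
\]
It satisfies $1\le\psi\le2$ and $\partial\psi,\partial\partial'\psi\le-c_p$ for
some $c_p>0$ depending only on $p$.

For $\rho\in(0,1)$, let $\varphi_\rho:[0,\infty)\to[0,1]$ be smooth and
non-increasing, equal to $1$ near $0$ and to $0$ on $[\rho,\infty)$, with
$|x\varphi_\rho'(x)|\le\rho$ and $|x^2\varphi_\rho''(x)|\le\rho$. A fixed
smooth step function of $\ln(x/\rho)/M$, for large $M$, has these properties.
The next lemma is the smoothing argument of Vondr\'ak~\cite{Von}.

\begin{lemma}\label{lem:cutoff}
Let $\Theta,\Gamma$ be $C^2$ functions on a unit cube whose coordinates include
$u,v$. Let $D=\|u-v\|^2$, or $D=\|u-v\|^2+q^2$ for a further coordinate $q$.
Suppose that $\Gamma-\Theta$ and its gradient vanish where $D=0$. With
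$\varphi=\varphi_\rho(D)$, the function
$\widehat\Theta=(1-\varphi)\Theta+\varphi\Gamma$ equals $\Gamma$ for small $D$
and is within $O(\rho)$ of $\Theta$. Each first or second derivative of
$\widehat\Theta$ is within $O(\rho)$ of the same convex combination of the
derivatives of $\Theta$ and $\Gamma$. The implied constants do not depend on
$\rho$.
\end{lemma}

\begin{proof}
Taylor's theorem gives $\Gamma-\Theta=O(D)$ and
$\nabla(\Gamma-\Theta)=O(\sqrt D)$. Also $\nabla D=O(\sqrt D)$ and
$\nabla^2D=O(1)$. So $\varphi\cdot(\Gamma-\Theta)=O(\rho)$, and every term in
which $\varphi$ is differentiated is
$O(|D\varphi_\rho'(D)|+|D^2\varphi_\rho''(D)|)=O(\rho)$.
\end{proof}

We now merge the blocks and the small part of the optimum into one new class of
very small density. The blocks play the role of its ordinary elements.

\begin{lemma}\label{lem:convert}
For all $\eps$ and $K$, and every sufficiently large $S$, there is $\eta>0$
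such that every $(K,S,\eta)$-model satisfies
$\nu\ge\gamma\,\Phi_1(\one,\zero,0)-30\eps$.
\end{lemma}

\begin{proof}
A constant function shows that $\gamma\le1$, so we may assume $\nu\le1$.

\emph{Step 1: smoothing.}
Let $\xi_0,\dots,\xi_k$ be independent, with a fixed smooth density supported
in $[1,2]$. Put $\xi=(\xi_1,\dots,\xi_k)$ and $t_0=\sigma/S$. For a function
$X$, define
\[
 X^*(u,v,t)=\E X\bigl((1-3\sigma)u+\sigma\xi,\ (1-3\sigma)v+\sigma\xi,\
 (1-\sigma\xi_0)(t+t_0)\bigr).
\]
Then $\Phi_0^*,\Phi_1^*$ are non-negative DR polynomials, and $\Delta^*$ is
non-increasing with values in $[-\eps,1]$. Integrating by parts in $\xi_c$
bounds $|(\partial_{u_c}+\partial_{v_c})\Delta^*|$ by $O(1/\sigma)$, and both
summands have the same sign. Integrating by parts in $\xi_0$ treats
$\partial_t\Delta^*$ similarly. So for some $C_1$ depending only on $\eps$ and
$K$,
\begin{equation}\label{eq:C1}
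 |\partial\Delta^*|\le C_1,\qquad (t+t_0)\,|\partial_t\Delta^*|\le C_1 .
\end{equation}
At a point $(y,y,t)$, the random argument is a diagonal point with parameters
in $Q$. Its density, and the first two derivatives of the density in $(y,t)$,
are bounded in terms of $\eps,K,S$. Hence (M2) and (M3) give a constant
$C_2=C_2(\eps,K,S)$ such that $e_c(y,t)=T_c\Phi_0^*(y,y,t)$ has $C^2$ norm at
most $C_2\eta$, and
\begin{equation}\label{eq:slope}
 \tfrac1S\partial_t\Phi_0^*(y,y,t)\ge\Delta^*(y,y,t)-2\sigma-C_2\eta
 \ge\Delta^*(y,y,t)-3\eps
\end{equation}
once $\eta$ is small. For feasible $(y,t)$, the random argument divided by
$1+2\eps$ is feasible. Thus Lemma~\ref{lem:dr}(a) gives
\begin{equation}\label{eq:starvalues}
 \Phi_0^*(y,y,t)\le(1+2\eps)\nu\ \text{ for feasible }(y,t),\qquad
 \Phi_1^*(\one,\zero,0)\ge(1-3\sigma)^2\Phi_1(\one,\zero,0).
\end{equation}

\emph{Step 2: exact balance in the old classes.}
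Put $\kappa(t)=\eps\bigl(6St+\sqrt{S(t+t_0)}\bigr)$ and
$\widetilde\Delta=\Delta^*+\eps\in[0,2]$. For $q\in[0,1]$, define
\[
 \Psi_q=\Phi_0^*+q\widetilde\Delta-\sum_c(u_c-v_c)\,e_c(\bar y,t)+\kappa(t)\psi .
\]
Since $T_c(u_c-v_c)=1$, we have $T_c\Psi_0=0$ whenever $u=v$. The function
$\Phi_q^*=\Phi_0^*+q\Delta^*$ is DR and non-negative. By~\eqref{eq:C1}
and~\eqref{eq:slope},
\[
 \partial_t\Phi_q^*\ge\partial_t\Phi_q^*(\one,\one,1)\ge-4\eps S-C_1 .
\]
We also have $\kappa\ge\eps\sqrt\sigma$, $\kappa'\ge6\eps S$ and
$-\kappa''\ge\eps\sqrt S/(6(t+t_0))$. Choose $S\ge1/\eps$ large in terms of
$C_1$, $c_p$ and $\eps$. Then choose $\eta$ so small that $\kappa\psi$ absorbs
the sum over $c$, whose $C^2$ norm is $O_{\eps,K,S}(\eta)$. We obtain
$\Psi_q\ge\Phi_q^*\ge0$ and
\begin{equation}\label{eq:strict}
 \partial\partial'\Psi_q\le0,\qquad
 \partial_t\partial\Psi_q\le-|\partial\widetilde\Delta|,\qquad
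 \partial_t^2\Psi_q\le-2|\partial_t\widetilde\Delta|,\qquad
 \partial_t\Psi_q\ge2 .
\end{equation}
Put $A(y,t)=\Psi_0(y,y,t)$ and $\Sigma=\frac1S\partial_tA$. Then $A$ is DR and
increasing in $t$. By~\eqref{eq:slope} and $\kappa'\ge6\eps S$,
\begin{equation}\label{eq:margin}
 \Sigma(y,t)\ge\widetilde\Delta(y,y,t)+\eps .
\end{equation}
From now on, implied constants may depend on everything chosen so far,
including the model.

\emph{Step 3: new coordinates.}
For $r\ge0$ and $z\in[0,1]$, substitute
\[
 t=1-e^{-r},\qquad q=Se^{-r}(1-e^{-z/S}),\qquad\text{so that}\qquad
 t+q/S=1-e^{-r-z/S}.
\]
We have $0\le q\le ze^{-r}$, $q_r=-q$, $0<q_z\le e^{-r}$, $q_{zz}=-q_z/S$ and
$q_{zr}=-q_z$. We claim that $\Theta_1=\Psi_q(u,v,t)$ is DR in $(u,v,r,z)$.
Indeed $\partial\partial'\Theta_1\le0$, and by~\eqref{eq:strict}
\begin{align*}
 \partial_z\partial\Theta_1&=q_z\,\partial\widetilde\Delta\le0,\qquad
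 \partial_z^2\Theta_1=q_{zz}\widetilde\Delta\le0,\qquad
 \partial_z\partial_r\Theta_1
 =q_z(e^{-r}\partial_t\widetilde\Delta-\widetilde\Delta)\le0,\\
 \partial_r\partial\Theta_1
 &=e^{-r}\partial_t\partial\Psi_q-q\,\partial\widetilde\Delta\le0,\\
 \partial_r^2\Theta_1
 &=\bigl(e^{-2r}\partial_t^2\Psi_q-2qe^{-r}\partial_t\widetilde\Delta\bigr)
 +\bigl(q\widetilde\Delta-e^{-r}\partial_t\Psi_q\bigr)\le0 .
\end{align*}

\emph{Step 4: turning the slope inequality into an equation.}
Let $\vartheta$ be a smooth even convex function with $\vartheta(x)=|x|$ for
$|x|\ge\eps$. With $\Sigma$ evaluated at $(\bar y,t)$, put
\[
 \widetilde\Sigma=\tfrac12\bigl(\Sigma+\widetilde\Delta
 +\vartheta(\Sigma-\widetilde\Delta)\bigr),\qquad
 d=\widetilde\Sigma-\widetilde\Delta .
\]
This smooth maximum of two non-increasing functions is non-increasing, and
$d\ge0$. By~\eqref{eq:margin}, $\widetilde\Sigma=\Sigma$ whenever $u=v$. With
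$\varphi=\varphi_\rho$ and $\chi(q)=\int_0^q\varphi\in[0,\rho]$, define
\[
 \Theta_2=\Theta_1+\chi(q)\,d .
\]
We have $\partial\partial'\Theta_2\le O(\rho)$. The other second derivatives
satisfy
\begin{align*}
 \partial_z\partial\Theta_2
 &=q_z\bigl((1-\varphi)\partial\widetilde\Delta
 +\varphi\,\partial\widetilde\Sigma\bigr)\le0,\qquad
 \partial_z^2\Theta_2\le(\varphi'q_z^2+\varphi q_{zz})\,d\le0,\\
 \partial_z\partial_r\Theta_2
 &=q_z\bigl(e^{-r}((1-\varphi)\partial_t\widetilde\Delta
 +\varphi\,\partial_t\widetilde\Sigma)-\widetilde\Delta-\varphi d-q\varphi'd\bigr)
 \le O(\rho e^{-r}),\\
 \partial_r\partial\Theta_2
 &\le-q\varphi\,\partial d+\chi e^{-r}\partial_t\partial d,\\
 \partial_r^2\Theta_2
 &\le(q^2\varphi'+q\varphi)\,d-2q\varphi e^{-r}\partial_td
 +\chi\,(e^{-2r}\partial_t^2d-e^{-r}\partial_td).
\end{align*}
Now $\varphi'\le0$ and
$q\varphi(q)\le\min\{\rho,e^{-r}\}\le\sqrt\rho\,e^{-r/2}$. So every second
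derivative of $\Theta_2$ that involves $r$ or $z$ is at most
$O(\sqrt\rho\,e^{-r/2})$.

\emph{Step 5: the new class.}
Regard $\Theta_2$ and $\Gamma=A(\bar y,t+q/S)$ as smooth functions of
$(u,v,t,q)$ on the unit cube. Where $u=v$ and $q=0$, they have the same value
and the same gradient. For $u$ and $v$ this follows from $T_c\Psi_0=0$, and for
$q$ it follows from $\widetilde\Delta+d=\Sigma$. Apply Lemma~\ref{lem:cutoff}
with $D=\|u-v\|^2+q^2$ and a parameter $\rho'$ to obtain $\widehat\Theta$.

In the coordinates $(u,v,r,z)$, the function
$\Gamma=A(\bar y,1-e^{-r-z/S})$ is non-negative and DR, because $A$ is DR and
increasing in $t$. All first and second derivatives of $t$ and $q$ in $(r,z)$
are $O(e^{-r})$. Choose $\rho'$ small in terms of $\rho$. By the chain rule,
$\widehat\Theta$ then satisfies $\partial\partial'\widehat\Theta\le O(\rho)$,
and its other second derivatives are at most $O(\sqrt\rho\,e^{-r/2})$. Hence,
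for small $\rho$,
\[
 \Theta=\widehat\Theta+\eps\psi\cdot\bigl(2-e^{-(r+z/S)/2}\bigr)
\]
is DR and satisfies $\Theta\ge\Theta_2\ge0$. Where $D$ is below some positive
threshold, $\Theta$ depends only on $\bar y$ and $r+z/S$.

Add a class $0$ with a small rational density $p_0$, and substitute $z=u_0$ and
$r=(1-p_0)v_0/(p_0S)$. This keeps $\Theta$ DR, and $r+z/S=\bar y_0/(p_0S)$. On
the diagonal of all $k+1$ classes we have
$q\le ze^{-r}=\frac{p_0S}{1-p_0}\,re^{-r}$, which tends to $0$ uniformly as
$p_0\to0$. So for small $p_0$, the function $\Theta$ depends only on
$(\bar y_0,\bar y)$ near the diagonal, and it is balanced.

If $y_0\le p_0$ and $y\le p$, then $t+q/S\le1/S$. By~\eqref{eq:starvalues}, the
diagonal value of $\Theta$ is then at most
$(1+2\eps)\nu+2\kappa(1/S)+4\eps\le\nu+22\eps$. At the point where every $u_c$
is $1$ and every $v_c$ is $0$, we have $t=0$ and $q\ge1-1/S$. There
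\[
 \Theta\ge\Phi_q^*(\one,\zero,0)\ge q\,\Phi_1^*(\one,\zero,0)
 \ge\Phi_1(\one,\zero,0)-8\eps .
\]
The lemma follows from the definition~\eqref{eq:gamma} of $\gamma$.
\end{proof}

\subsection{Approximation guarantee}

\begin{proof}[Proof of the approximation guarantee in Theorem~\ref{thm:main}(i)]
Lemmas~\ref{lem:model} and~\ref{lem:convert} give
\[
 \mathrm{ALG}\ge\nu-2\eps\ge\gamma(1-4\eps)-32\eps .
\]
By Lemma~\ref{lem:weights}, the output has value at least
$(1-3\eps)(1-\eps)\mathrm{ALG}$ times the optimum of the input instance. This
ratio is $\gamma-O(\eps)$, and we rescale $\eps$.
\end{proof}

\subsection{The matching lower bound}

The argument is that of~\cite{Von}, with balance in place of a symmetry group.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Take a balanced $(\Phi,p)$ with $\Phi(\one,\zero)=1$ and
$\max_{y\le p}\Phi(y,y)\le\gamma+\eps/2$. The function
$\Gamma=\Phi(\bar y,\bar y)$ is DR, and by balance it has the same value and
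gradient as $\Phi$ when $u=v$. Apply Lemma~\ref{lem:cutoff} with
$D=\|u-v\|^2$ and add $\eps\psi/8$. For small $\rho$, this gives a non-negative
DR function $\widehat\Phi$ with $\widehat\Phi(\one,\zero)\ge1$ and
$\widehat\Phi(y,y)\le\gamma+3\eps/4$ for $y\le p$. Moreover,
$\widehat\Phi(u,v)=\widehat\Phi(\bar y,\bar y)$ whenever $\|u-v\|$ is below
some positive constant.

Take $k$ disjoint classes $\N_c$ of a size $n_0$ such that every $p_cn_0$ is an
integer. The partition matroid allows $p_cn_0$ elements of $\N_c$. Choose
independent uniformly random subsets $O_c\subseteq\N_c$ of size $p_cn_0$, and
define
\[
 f(X)=\widehat\Phi(u,v),\qquad
 u_c=\frac{|X\cap O_c|}{|O_c|},\qquad
 v_c=\frac{|X\cap(\N_c\setminus O_c)|}{|\N_c\setminus O_c|}.
\]
This function is non-negative, and it is submodular because $\widehat\Phi$ is
DR. The set $\bigcup_cO_c$ is independent and has value at least $1$.

The vector $\bar y=(|X\cap\N_c|/n_0)_c$ does not depend on the $O_c$, and
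neither does $f_0(X)=\widehat\Phi(\bar y,\bar y)$. By Hoeffding's inequality
for sampling without replacement, each fixed $X$ has $f(X)=f_0(X)$ except with
probability $e^{-\Omega(n)}$. Fix the random bits of an algorithm, and consider
its queries and its output on $f_0$. If it makes at most $e^{cn}$ queries and
$c$ is small, then with probability $1-o(1)$ the functions $f$ and $f_0$ agree
on all these sets. In that case it returns the same independent set on $f$, of
value at most $\gamma+3\eps/4$. Since $\widehat\Phi$ is bounded, the expected
value is at most $\gamma+3\eps/4+o(1)$. Some choice of the $O_c$ therefore
gives an expected ratio below $\gamma+\eps$.
\end{proof}

\subsection{Oracle complexity and implementation}

For fixed $\eps$, the numbers of scales, classes, blocks and tests are
constant. Every expectation computed in Step~2 is an explicit sum over the
polynomial support of $U$ and at most $2^L$ sets of blocks. Admissibility is a
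membership question for $P(\M)$. The net, the number of gradient steps and the
length of each local search are polynomial in $n$. Rounding each iterate down
to a sufficiently fine inverse-polynomial grid keeps it in $P(\M)$ and keeps
its bit length polynomial, with negligible effect on the bound in
Lemma~\ref{lem:learn}.

Steps~1, 3 and~4 are polynomial by Lemmas~\ref{lem:weights}
and~\ref{lem:round}. All distributions are enumerated and no random choice is
made. The running time and the number of oracle queries are thus
$n^{O_\eps(1)}$, which completes the proof of Theorem~\ref{thm:main}.

\section{Conclusion}\label{sec:conclusion}

The optimal value-oracle ratio for non-negative submodular maximization under a
matroid constraint is the constant $\gamma$ of~\eqref{eq:gamma}, and a
deterministic polynomial-time algorithm comes arbitrarily close to it. Any
future randomized guarantee for this problem is automatically a guarantee for
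this algorithm.

Two questions remain. The first is the numerical value of $\gamma$. Our bounds
on it are inherited from~\cite{AD} and~\cite{AL}, and we have not shown that
either is strict. By Theorem~\ref{thm:main}, this is now purely a question
about DR functions. The second is the running time, whose exponent grows
extremely fast as $\eps$ decreases. It would be interesting to achieve
$\gamma-\eps$ with an exponent independent of $\eps$.

\end{document}
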